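\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb{G}}
\newcommand{\Gh}{\widehat{\mathbb{G}}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Np}{\mathfrak{N}_\psi}
\newcommand{\Pol}{\mathrm{Pol}(\G)}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ten}{\otimes}
\newcommand{\oten}{\overline{\otimes}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\om}{\omega}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Amenability and bounded covariant projections]{Amenability and bounded covariant projections for locally compact quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

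\begin{abstract}
Crann proved that the dual of a locally compact quantum group $\G$ is amenable exactly when $L^\infty(\G)$ is $1$-injective as an operator $L^1(\G)$-module. We remove the constant from this theorem and, to a large extent, the operator space structure. For every $\G$, amenability of $\Gh$ is equivalent to injectivity of $L^\infty(\G)$ with no control of norms, to flatness of the trace class convolution algebra as a Banach module over itself, and to co-amenability of $\G$. If $\G$ is compact or has trivial scaling group, it already follows from the existence of one \emph{bounded} $L^1(\G)$-module projection of $\B(L^2(\G))$ onto $L^\infty(\G)$. In particular, a locally compact group $G$ is amenable if and only if $VN(G)$ is complemented in $\B(L^2(G))$ as a Banach $A(G)$-module.
\end{abstract}
\maketitle

\section{Introduction}

Beyond discrete groups, injectivity of $VN(G)$ does not detect amenability of $G$, since it holds for all separable connected groups \cite{Co}. Crann and Neufang \cite{CN} recovered amenability by requiring a covariant conditional expectation, and Crann \cite[Theorem 5.1]{C} put this in homological form. He showed that the dual of a locally compact quantum group $\G$ is amenable if and only if $L^\infty(\G)$ is $1$-injective over $L^1(\G)$, if and only if $\B(L^2(\G))$ is $1$-injective over the convolution algebra $(\T(L^2(\G)),\rhd)$.

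That proof depends on the constant $1$. A contractive projection is a conditional expectation, and the invariant mean comes from its positivity and its bimodule property. The theorem of Christensen--Sinclair \cite{CS} and Pisier \cite{P2} replaces a completely bounded projection by a contractive one, but does not preserve covariance. Using it, Crann and Tanko \cite[\S3]{CT} showed that if $VN(G)$ is $C$-injective over $A(G)$, then the closed inner amenable subgroups of $G$ are amenable. Projections which are merely bounded were studied, without covariance and for particular classes of von Neumann algebras, in \cite{HP,CS,CW}.

Our main result, Theorem \ref{t:main}, shows that amenability of $\Gh$ follows from far weaker hypotheses than those of \cite{C}. For arbitrary $\G$, injectivity of either module suffices, with no control of norms. So does flatness of $(\T(L^2(\G)),\rhd)$, which is a property of the Banach algebra alone. When $\G$ is compact or has trivial scaling group, a single bounded module projection onto $L^\infty(\G)$ is enough. This covers locally compact groups, their duals, all Kac algebras and all compact quantum groups. We have not been able to decide whether a bounded projection suffices for non-compact $\G$ with non-trivial scaling group.

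The argument deduces co-amenability of $\G$ from these hypotheses, so it also yields the duality between amenability and co-amenability. This duality was proved for compact $\G$ in \cite{Ru,To} and under the approximation property in \cite{C2}, and flatness was proposed as a route to it in \cite{CN}.

The proof has two parts. First, if $\G$ is not co-amenable, we split a coefficient of the regular representation, covariantly, into a small column and a small row. Decompositions of this kind go back to the use of Littlewood functions by Bo\.zejko \cite{Bo} and to the row and column methods of \cite{HP,P2}. Second, we average a bounded projection, keeping it covariant, until it is almost bounded on covariant columns and rows. Here matrix units suppress one of the two terms in the non-commutative Grothendieck inequality, a device familiar from \cite{H1} and from Hochschild cohomology \cite{SS}. The difficulty is to make it compatible with covariance.

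Section 2 collects the notions of injectivity and the inequalities we need, and section 3 recalls facts on quantum groups. The decomposition and the averaging are carried out in section 4. The main theorem and its consequences are in section 5.

\section{Preliminaries}

Let $\mathcal A$ be a completely contractive Banach algebra. As in \cite{C}, $\mathbf{mod}-\mathcal A$ is the category of right operator $\mathcal A$-modules and completely bounded module maps. We call $X$ \emph{injective} in $\mathbf{mod}-\mathcal A$ if every morphism into $X$ from a closed submodule of a module $Y$ extends to a morphism on $Y$. It is \emph{$C$-injective} if the extension can be chosen to increase the completely bounded norm by a factor of at most $C$.

A Banach algebra $\mathcal A$ is \emph{flat}, as a left Banach module over itself, if $\mathcal A^*$ is injective in the sense of Banach homology. When products span a dense subspace of $\mathcal A$, this means that
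$$\Delta:\mathcal A^*\to\B(\mathcal A,\mathcal A^*),\qquad \Delta(x)(a)=x\cdot a,$$
has a bounded left inverse which is a module map for the action $(\Psi\cdot a)(b)=\Psi(ab)$ \cite[Proposition 1.7]{DP}.

Inner products are linear in the first variable, $\om_{\xi,\eta}=\la\,\cdot\,\xi,\eta\ra$ and $\om_\xi=\om_{\xi,\xi}$. For families of operators $X=(X_i)$ and $Y=(Y_l)$ we write $X^*=(X_i^*)$, $XY=(X_iY_l)_{i,l}$, and
$$\norm{X}_c=\Big\|\sum_iX_i^*X_i\Big\|^{1/2},\qquad \norm{X}_r=\norm{X^*}_c .$$
Both norms are submultiplicative. If $\norm X_c<\infty$ and $\eta$ is a square summable family of scalars, then $X[\eta]:=\sum_i\overline{\eta_i}X_i$ converges in norm.

For a linear map $E$ put $E(X)=(E(X_i))$ and $E^\dagger(x)=E(x^*)^*$. We call $E$ \emph{column bounded} if $\norm{E(X)}_c\le C\norm X_c$ for some $C$ and all $X$, and \emph{row bounded} if $E^\dagger$ is column bounded. Completely bounded maps have both properties. For bounded maps we rely on the little Grothendieck inequality.

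\begin{thrm}[\cite{P1,H2}]\label{t:GT} If $\Phi$ is a bounded linear map from a $C^*$-algebra to a Hilbert space, then $\sum_i\norm{\Phi(X_i)}^2\le\norm\Phi^2(\norm X_c^2+\norm X_r^2)$ for every family $X$.\end{thrm}

Applying this to the maps $x\mapsto E(x)\xi$ and $x\mapsto E^\dagger(x)\xi$, we obtain for every bounded map $E$ between $C^*$-algebras
\begin{equation}\label{e:GT}\max(\norm{E(X)}_c,\norm{E(X)}_r)\le\norm E(\norm X_c+\norm X_r).\end{equation}

\begin{lem}\label{l:fubini} Let $E$ be a bounded map on $\B(H)$. Suppose that $(X_i)$ and $(Y_l)$ have finite column and row norms, and that $(a_i)$ and $(b_l)$ have finite column norms. Then the two iterated sums of $a_i^*E(X_iY_l)b_l$ exist in the weak operator topology and are equal.\end{lem}

\begin{proof} The inner sums exist by \eqref{e:GT}. Fix $\xi,\eta\in H$ and finite index sets $I_0,L_0$. By \eqref{e:GT}, the map $x\mapsto\sum_{l\in L_0}E(xY_l)b_l\xi$ has norm at most $\norm E(\norm Y_c+\norm Y_r)(\sum_{l\in L_0}\norm{b_l\xi}^2)^{1/2}$. Theorem \ref{t:GT} then gives
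$$\Big|\sum_{I_0\times L_0}\la E(X_iY_l)b_l\xi,a_i\eta\ra\Big|\le C\Big(\sum_{I_0}\norm{a_i\eta}^2\Big)^{1/2}\Big(\sum_{L_0}\norm{b_l\xi}^2\Big)^{1/2},$$
with $C$ independent of $I_0$ and $L_0$. So the sums over finite rectangles converge, and both iterated sums equal their limit.\end{proof}

The next lemma is a form of a theorem of Smith \cite{Sm}.

\begin{lem}\label{l:smith} Let $M\subseteq\B(H)$ be a von Neumann algebra in standard form. Let $\Phi:\B(H\ten H)\to\B(H)$ be bounded, with $\Phi((a\ten1)X(b\ten1))=a\Phi(X)b$ for $a,b\in M$. Then $\Phi$ is completely bounded.\end{lem}

\begin{proof} Given $\xi_1,\dots,\xi_n\in H$, choose $\xi$ with $\om_\xi=\sum\om_{\xi_j}$ on $M'$. The isometry $m'\xi\mapsto(m'\xi_j)_j$ gives a contractive column $(b_j)$ over $M$ with $b_j\xi=\xi_j$. Write $\eta_i=a_i\eta$ in the same way. Then
$$\sum_{i,j}\la\Phi(X_{ij})\xi_j,\eta_i\ra=\Big\la\Phi\Big(\sum_{i,j}(a_i^*\ten1)X_{ij}(b_j\ten1)\Big)\xi,\eta\Big\ra,$$
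which has modulus at most $\norm\Phi\norm{[X_{ij}]}\norm\xi\norm\eta$.\end{proof}

\section{Locally Compact Quantum Groups}

Let $\G$ be a locally compact quantum group \cite{KV} with co-multiplication $\Gamma$ and right Haar weight $\psi$. We follow the conventions of \cite{C} and abbreviate
$$N=L^\infty(\G),\qquad A=L^\infty(\Gh)',\qquad \B=\B(L^2(\G)),\qquad\T=\B_*.$$
The algebras $N$, $A$ and $L^\infty(\Gh)$ are in standard form on $L^2(\G)$. The fundamental unitaries $W\in N\oten L^\infty(\Gh)$ and $V\in A\oten N$ give two co-associative extensions of $\Gamma$ to $\B$,
$$\Gamma^l(X)=W^*(1\ten X)W,\qquad\Gamma^r(X)=V(X\ten1)V^*.$$
We have $\Gamma^l(a)=1\ten a$ for $a\in A$, while only scalars $x\in N$ satisfy $\Gamma(x)=1\ten x$. For $f\in L^1(\G)$, $x\in N$, $X\in\B$ and $\nu,\nu'\in\T$ we write
\begin{gather*}x\star f=(f\ten\id)\Gamma(x),\qquad f\star x=(\id\ten f)\Gamma(x),\qquad X\lhd f=(f\ten\id)\Gamma^l(X),\\
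X\rhd\nu=(\nu\ten\id)\Gamma^r(X),\qquad \nu\rhd\nu'=(\nu\ten\nu')\circ\Gamma^r.\end{gather*}
Thus $N$ is a submodule of the operator $L^1(\G)$-module $(\B,\lhd)$. Since $\Gamma^r$ is injective, products span a dense subspace of $(\T,\rhd)$.

The algebra $A$ underlies the quantum group $\Gh'$, whose left fundamental unitary is $V$. The pentagonal relation reads
\begin{equation}\label{e:penta}(\id\ten\Gamma)(V)=V_{12}V_{13},\qquad V_{12}^*V_{23}V_{12}=V_{13}V_{23}.\end{equation}
We use the regular representations
$$\lambda(\om)=(\om\ten\id)(V)\in N\quad(\om\in A_*),\qquad\rho(f)=(\id\ten f)(V)\in A\quad(f\in L^1(\G)).$$
Both are contractive homomorphisms for convolution. The range of $\rho$ is weak* dense in $A$, and $\rho(f)^*$ lies in this range for a dense set of $f$.

Let $\hat S=\hat R\hat\tau_{-i/2}$ be the antipode of $\Gh'$. Let $\Lambda$ be the GNS map of $\psi$ and $J_\psi$ its modular conjugation. For $c\in\Np$ put $\xi_c=J_\psi\Lambda(c)$ and $c'=J_\psi cJ_\psi$. We shall use the following standard facts.

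\begin{itemize}
\item[(F1)] $\lambda(\om\circ\hat\tau_t)$ and $\lambda(\om\circ\hat R)$ have the same norm as $\lambda(\om)$ \cite[\S2]{KV}.
\item[(F2)] $\lambda(\alpha)^*=\lambda(\beta)$ if and only if $\beta(a)=\overline{\alpha(\hat S(a)^*)}$ for all $a$ in the domain of $\hat S$ \cite[\S2]{KV}. In that case $\beta(1)=\overline{\alpha(1)}$.
\item[(F3)] $\Lambda(f\star x)=\rho(f)\Lambda(x)$ for $x\in\Np$, and $\psi(f\star x)=\psi(x)$ for every normal state $f$ and every $x\in N_+$ \cite[\S3]{KV}.
\item[(F4)] $x\xi_c=c'\Lambda(x)$ for $x,c\in\Np$, and $\psi=\sup\{\om_{\xi_c}:c\in\Np,\ \norm c\le1\}$ on $N_+$ \cite[Chapter VII]{Ta}.
\item[(F5)] If $Y\in N\oten N$ and $(\Gamma\ten\id)(Y)=(\id\ten\Gamma)(Y)$, then $Y\in\Gamma(N)$ \cite[Theorem 2.7]{Va}.
\item[(F6)] $\G$ is co-amenable if and only if some net of unit vectors $\xi_\alpha$ satisfies $\norm{V(\eta\ten\xi_\alpha)-\eta\ten\xi_\alpha}\to0$ for all $\eta$. In that case $\Gh$ is amenable \cite[Theorems 3.1 and 3.2]{BT}.
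\end{itemize}

A \emph{corepresentation} is a unitary $u=[u_{ij}]\in\B(\ell^2(I))\oten N$ such that $(\id\ten\Gamma)(u)=u_{12}u_{13}$. We regard $V$ as one by fixing an orthonormal basis of $L^2(\G)$. In two cases we choose the basis with care.

\emph{Case} (T): \emph{the scaling group of $\G$ is trivial.} Then $\hat\tau$ is trivial, and $\hat S(a)=\hat R(a)=Ja^*J$, where $J$ is the modular conjugation of the left Haar weight of $\G$. By (F2), $\lambda(\om_{\zeta,\eta})^*=\lambda(\om_{J\zeta,J\eta})$. We take a basis fixed by $J$, so that all entries $V_{ij}$ are self-adjoint.

\emph{Case} (C): \emph{$\G$ is compact and its scaling group is non-trivial.} Then $\psi$ is a state and $A$ is a product of matrix algebras. The algebra $\Pol$ of coefficients of finite-dimensional corepresentations is weak* dense in $N$ and is spanned by eigenvectors of the modular group. Each minimal central projection of $A$ has finite-dimensional range contained in $\Lambda(\Pol)$, and we take a basis adapted to these ranges. Every finite-dimensional corepresentation $u$ has, in a suitable orthonormal basis, weights $Q_j>0$ such that
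\begin{equation}\label{e:Q}\sum_kQ_ku_{kj}u_{kl}^*=\delta_{jl}Q_j1.\end{equation}
The scaling group fixes $u_{kj}$ when $Q_k=Q_j$. See \cite[Chapter 1]{NT} for these facts.

\section{$L^1(\G)\curvearrowright\B(L^2(\G))$}

From now on, a \emph{module map} is a bounded linear map $E$, from $\B$ or $N$ into $N$, such that $E(X\lhd f)=E(X)\star f$. A \emph{module projection} is a module map on $\B$ which is the identity on $N$. Both classes are stable under $E\mapsto E^\dagger$.

Let $u$ be a corepresentation. A family $Z=(Z_i)_{i\in I}$ in $\B$ with $\norm Z_c<\infty$ is a \emph{$u$-column} if
$$\Gamma^l(Z_i)=\sum_ju_{ij}\ten Z_j,\qquad i\in I.$$
Viewing $Z$ as an operator from $L^2(\G)$ to $\ell^2(I)\ten L^2(\G)$, this says that $(\id\ten\Gamma^l)(Z)=u_{12}Z_{13}$. A \emph{covariant column} is a $u$-column for some $u$. It is \emph{finite} if $I$ is finite. Products and finite direct sums of covariant columns are covariant, for the tensor product and the direct sum of the corepresentations.

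For $\zeta\in\ell^2(I)$, the family $u\zeta=(\sum_ju_{ij}\zeta_j)_i$ is a $u$-column in $N$, and
\begin{equation}\label{e:inner}\sum_i(u\eta)_i^*(u\zeta)_i=\la\zeta,\eta\ra1,\qquad(V\zeta)[\eta]=\lambda(\om_{\zeta,\eta}).\end{equation}
In case (T) we have $(V\zeta)^*=V(J\zeta)$, so that $\norm{V\zeta}_r=\norm{V\zeta}_c=\norm\zeta$.

\begin{lem}\label{l:columns} Let $Z$ be a $u$-column and $E$ a module map defined on its entries.
\begin{enumerate}
\item If $\norm{E(Z)}_c<\infty$, then $E(Z)=u\zeta$ for a vector $\zeta$ of norm $\norm{E(Z)}_c$.
\item If $E$ is defined on $\B$, $\norm Z_r<\infty$ and $y$ is a $u$-column in $N$, then $T(X)=\sum_iy_i^*E(Z_iX)$ defines a module map on $\B$, of norm at most $\norm E\norm y_c(\norm Z_c+\norm Z_r)$.
\end{enumerate}\end{lem}

\begin{proof} (1) The series $Z_i\lhd f=\sum_jf(u_{ij})Z_j$ converges in norm, because $(f(u_{ij}))_j$ is square summable. Applying $E$ shows that $E(Z)$ is a $u$-column. Hence $(\id\ten\Gamma)(u^*E(Z))=(u^*E(Z))_{13}$, so the entries of $u^*E(Z)$ are scalars.

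(2) The norm estimate follows from \eqref{e:GT}. Put $Y=ZX$. For $\xi\in L^2(\G)$ and $\Xi\in\ell^2(I)\ten L^2(\G)$ we have
$$(\om_{\xi,\Xi}\ten\id)(\id\ten\Gamma)(E(Y))=E\big((\om_{\xi,\Xi}\ten\id)(\id\ten\Gamma^l)(Y)\big).$$
Indeed, for $\Xi=\delta_i\ten\xi'$ this is the module property, and both sides are norm continuous in $\Xi$. Take $\Xi=u(\delta_k\ten\xi')$ and $f=\om_{\xi,\xi'}$. Since
$$u_{12}^*(\id\ten\Gamma^l)(Y)=Z_{13}\Gamma^l(X)_{23},$$
slicing the $k$-th entry of $u_{12}^*(\id\ten\Gamma)(E(Y))$ by $f$ gives $E(Z_k(X\lhd f))$. Now $\Gamma(T(X))=y_{13}^*u_{12}^*(\id\ten\Gamma)(E(Y))$, so $T(X)\star f=T(X\lhd f)$.\end{proof}

The next proposition is the obstruction on which the whole paper rests.

\begin{prop}\label{p:split} Suppose that $\G$ is not co-amenable, and let $\varepsilon>0$. There are $V$-columns $Z,Z'$ with $\norm Z_c,\norm{Z'}_c\le\varepsilon$ such that every module projection $E$ satisfies
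\begin{equation}\label{e:key}\norm{E(Z)}_c+2\norm{E^\dagger(Z')}_c\ge1.\end{equation}
In cases {\rm(T)} and {\rm(C)}, $Z$ and $Z'$ can be taken with finite row norms.\end{prop}

\begin{proof} We first find a normal state on $A$ whose image under $\lambda$ has norm less than $1$. Suppose there is none. Given unit vectors $\eta_1,\dots,\eta_n$, put $x=\lambda(\frac1n\sum\om_{\eta_j})$. Then $\frac12(x+x^2)$ is the image of a state, so there are unit vectors $\xi_k$ with $\norm{x\xi_k+x^2\xi_k}\to2$. It follows that $\norm{x\xi_k}\to1$ and $\norm{x^2\xi_k-x\xi_k}\to0$. The vectors $\xi_k'=x\xi_k/\norm{x\xi_k}$ therefore satisfy $\la x\xi_k',\xi_k'\ra\to1$. Hence $\la V(\eta_j\ten\xi'_k),\eta_j\ten\xi'_k\ra\to1$ for each $j$, which by (F6) contradicts our hypothesis.

Put $\delta=(\varepsilon/8)^2$. Taking a convolution power, we obtain a normal state $\om_0$ with $\norm{\lambda(\om_0)}<\delta$. In case (C) we perturb it so that it is supported on finitely many blocks of $A$. With $g(z)=\pi^{-1/2}e^{-z^2}$, define
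$$\om=\int g(t)\,\om_0\circ\hat\tau_t\,dt,\qquad\om'=\om\circ\hat R,\qquad\om^\sharp=\int g(t+i/2)\,\om_0\circ\hat\tau_t\circ\hat R\,dt.$$
By (F1), the states $\om$ and $\om'$ have images of norm at most $\delta$. Shifting the contour shows that $\om^\sharp$ extends $\om\circ\hat S$, so $\lambda(\om^\sharp)=\lambda(\om)^*$ by (F2). Write $\om=\om_\zeta$ and $\om'=\om_{\zeta'}$ with unit vectors $\zeta,\zeta'$. Since $|g(t+i/2)|=e^{1/4}g(t)$, the Cauchy--Schwarz inequality gives $|\om^\sharp(a)|\le2\norm{a\zeta'}$ for $a\in A$. Thus $\om^\sharp=\om_{\zeta',\eta'}$ with $\norm{\eta'}\le2$. Setting $x=\lambda(\om)$, $y=V\zeta$ and $y'=V\zeta'$, we have
$$y[\zeta]=x,\qquad y'[\eta']=x^*.$$

Next we construct a superharmonic element of $A$. Let $\mu=\frac12(\om+\om')$, and consider the completely positive map on $A$ given by
$$P(a)=(\mu\ten\id)(V^*(1\ten a)V)=\tfrac12\sum_iy_i^*ay_i+\tfrac12\sum_iy_i'^*ay_i'.$$
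By \eqref{e:penta}, $P(\rho(f))=\rho(f(\lambda(\mu)\,\cdot\,))$, so $\norm{P^n(\rho(f))}\le\delta^n\norm f$. Let $\mathcal F$ be a finite set of functionals $f$ with $\rho(f)^*\in\rho(L^1(\G))$. Then $h_0=\sum_{f\in\mathcal F}\rho(f)^*\rho(f)$ belongs to $\rho(L^1(\G))$, and
$$h=\sum_{n\ge0}(2\delta)^{-n}P^n(h_0)$$
converges in norm. We have $h\ge h_0$ and $P(h)\le2\delta h$. Consequently
\begin{equation}\label{e:super}\sum_iy_i^*hy_i\le4\delta h,\qquad\sum_iy_i'^*hy_i'\le4\delta h.\end{equation}

Let $p_n\in A$ be the spectral projection of $h$ for $[4^n,4^{n+1})$, $n\in\mathbb Z$, and let $p=\sum p_n$. For $k\in\mathbb Z$ put $D_k(X)=\sum_np_{n+k}Xp_n$. As $\Gamma^l(p_n)=1\ten p_n$, the families $D_k(y)$ and $D_k(y')$ are $V$-columns. By \eqref{e:super},
$$\sum_iD_k(y_i)^*D_k(y_i)=\sum_np_n\Big(\sum_iy_i^*p_{n+k}y_i\Big)p_n\le\sum_n4^{-n-k}\,4\delta\,p_nhp_n\le16\delta\,4^{-k}.$$
So $\norm{D_k(y)}_c\le4\sqrt\delta\,2^{-k}$, and the same holds for $y'$. Therefore
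$$Z_{\mathcal F}=\sum_{k\ge0}D_k(y),\qquad Z'_{\mathcal F}=\sum_{k\ge1}D_k(y')$$
are $V$-columns of column norm at most $8\sqrt\delta=\varepsilon$. Since $D_k(x^*)^*=D_{-k}(x)$, comparing the corners $p_m(\cdot)p_n$ gives
$$pxp=Z_{\mathcal F}[\zeta]+Z'_{\mathcal F}[\eta']^*.$$
As $\mathcal F$ increases, $p\to1$ strongly. Passing to a weak* cluster point, we obtain $V$-columns $Z,Z'$ of column norm at most $\varepsilon$ with
\begin{equation}\label{e:split}\lambda(\om)=Z[\zeta]+Z'[\eta']^*.\end{equation}

Let $E$ be a module projection. We may assume that both norms in \eqref{e:key} are finite. By Lemma \ref{l:columns}, $E(Z)=V\zeta_1$ and $E^\dagger(Z')=V\zeta_2$. Applying $E$ to \eqref{e:split} yields
$$\lambda(\om-\om_{\zeta_1,\zeta})=\lambda(\om_{\zeta_2,\eta'})^*.$$
By (F2), $1-\la\zeta_1,\zeta\ra=\overline{\la\zeta_2,\eta'\ra}$. Thus $1\le\norm{\zeta_1}+2\norm{\zeta_2}$, which is \eqref{e:key}.

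It remains to consider the row norms. In case (C), the states $\om$ and $\om'$ are supported on finitely many blocks. So $y$ and $y'$, and hence $Z$ and $Z'$, have only finitely many non-zero entries. In case (T), we have $y^*=V(J\zeta)$ and $\om_{J\zeta}=\om'$ on $A$, so \eqref{e:super} also holds for $y^*$. Hence $\norm{D_{-k}(y)}_r=\norm{D_k(y^*)}_c\le4\sqrt\delta\,2^{-k}$. It follows that
$$Z_{\mathcal F}=pyp-\sum_{k\ge1}D_{-k}(y)$$
has row norm at most $1+\varepsilon$. The same argument applies to $Z'_{\mathcal F}$, and the bounds pass to the limit.\end{proof}

Proposition \ref{p:split} already excludes projections which are column and row bounded. The rest of this section deals with bounded projections. Inequality \eqref{e:GT} involves row norms, and in case (C) the row norm of a covariant column can be much larger than its column norm. The following lemma corrects this.

\begin{lem}\label{l:correct} In case {\rm(C)}, the von Neumann algebra $N$ is not finite. Moreover, for every finite covariant column $v$ in $N$ with $\norm v_c=1$ there is a finite covariant column $v'$ in $N$ with
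$$\norm{v'}_c=1,\qquad\norm{v'}_r\le1,\qquad\norm{v'v}_r\le2.$$\end{lem}

\begin{proof} Let $u$ be a finite-dimensional corepresentation, in a basis where \eqref{e:Q} holds, and put $d=\sum_jQ_j^{-1}$. The family $w_{kj}=(dQ_j)^{-1/2}u_{kj}$ is a covariant column, for a multiple of $u$, with $\sum w_{kj}^*w_{kj}=1$. Let $\Theta(z)=\sum w_{kj}zw_{kj}^*$. Unitarity of $u$ and \eqref{e:Q} give
$$\sum_{k,j}Q_k^{-1}u_{kj}u_{kj}^*=d1=\sum_{k,j}Q_kQ_j^{-2}u_{kj}u_{kj}^*.$$
Hence
$$B:=1-\Theta(1)=\frac1{2d}\sum_{k,j}Q_k^{-1}\Big(1-\frac{Q_k}{Q_j}\Big)^2u_{kj}u_{kj}^*\ge0.$$
Every tracial state vanishes on $B$. If $N$ were finite, we would get $u_{kj}=0$ whenever $Q_k\ne Q_j$, for every $u$. The scaling group would then be trivial.

Now write $v=u\zeta$ by Lemma \ref{l:columns}. A unitary change of basis affects none of the norms involved, so we may assume \eqref{e:Q}. Let $v'$ be the direct sum of the products $n^{-1/2}w^s$, $0\le s<n$, and put $\Theta_n=\frac1n\sum_{s<n}\Theta^s$. Then $\norm{v'}_c=1$, and
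$$\norm{v'}_r^2=\norm{\Theta_n(1)}\le1,\qquad\Theta_n(B)=\tfrac1n(1-\Theta^n(1))\le\tfrac1n.$$
Split $v=v^0+v^1$, where $v^0_k=\sum_{j:Q_j=Q_k}u_{kj}\zeta_j$. If $\zeta^t$ is the part of $\zeta$ supported on $\{j:Q_j=t\}$, then \eqref{e:Q} gives
$$\sum_{k:Q_k=t}v^0_kv_k^{0*}\le\sum_k\frac{Q_k}t(u\zeta^t)_k(u\zeta^t)_k^*=\norm{\zeta^t}^2 .$$
So $\norm{v^0}_r\le1$. By the Cauchy--Schwarz inequality,
$$\sum_kv^1_kv_k^{1*}\le\sum_{Q_k\ne Q_j}u_{kj}u_{kj}^*\le cB,$$
where $c$ depends only on $u$. Thus $\norm{v'v}_r\le1+(c/n)^{1/2}$, and it suffices to take $n\ge c$.\end{proof}

In case (T) we need to know that module maps on $N$ act boundedly on $L^2(\G)$, although they are neither normal nor completely bounded in general.

\begin{lem}\label{l:symbol} In case {\rm(T)}, let $T:N\to N$ be a module map. If $x\in\Np$, then $T(x)\in\Np$ and $T(V\Lambda(x))=V\Lambda(T(x))$.\end{lem}

\begin{proof} By \eqref{e:GT} and Lemma \ref{l:columns}, $T(V\Lambda(x))=V\zeta$ for some $\zeta$. By (F3) and (F4),
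\begin{equation}\label{e:gns}\Gamma(x)(\xi_c\ten\xi)=(c'\ten1)V(\Lambda(x)\ten\xi),\qquad c\in\Np,\ \xi\in L^2(\G).\end{equation}
Equivalently, $x\star\om_{\xi_c,\eta}=(V\Lambda(x))[c'^*\eta]$ for all $\eta$. Applying $T$ and writing $z=T(x)$, we get
$$\Gamma(z)(\xi_c\ten\xi)=(c'\ten1)V(\zeta\ten\xi).$$
For $\norm\xi=1$ and $\norm c\le1$ this gives $\om_{\xi_c}(\om_\xi\star(z^*z))\le\norm\zeta^2$. By (F4) and (F3), $\psi(z^*z)\le\norm\zeta^2$. So \eqref{e:gns} applies to $z$, and comparing the two formulas gives $\Lambda(z)=\zeta$.\end{proof}

Recall that $N$ fails to be subhomogeneous precisely when, for every $m$, it contains $m$ non-zero, mutually orthogonal, equivalent projections. The next lemma says that a certain covariant average of a module map is controlled by its values on a family with small row norm.

\begin{lem}\label{l:test} Assume {\rm(T)} or {\rm(C)}, and that $N$ is not subhomogeneous. There is a constant $K$ with the following property. For each $m\ge1$ there are columns $v,\tilde v$ in $N$ for one corepresentation, a finite covariant column $v'$ in $N$, and a finite family $x$ in $N$, such that
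\begin{enumerate}
\item $\sum_i\tilde v_i^*v_i=1$, $\ \norm v_c,\norm{\tilde v}_c\le K$ and $\norm v_r<\infty$;
\item $\norm{v'}_c=1$, $\ \norm{v'}_r\le1$ and $\norm{v'v}_r\le2K$;
\item $\norm x_c\le1$ and $\norm x_r\le m^{-1/2}$;
\item $\norm{\sum_iT(v_i^*)\tilde v_i}\le K\norm{T(x)}_c$ for every module map $T:N\to N$.
\end{enumerate}\end{lem}

\begin{proof} If $N$ is not finite, fix a projection $q\ne0$ and partial isometries $s_1,s_2,\dots$ in $N$ with initial projection $q$ and mutually orthogonal ranges.

\emph{Case} (T). We claim that there is a constant $K\ge1$ such that, for each $m$, one can find contractions $b,c\in\Np$ and partial isometries $s_1,\dots,s_m$ with orthogonal ranges satisfying
$$s_j^*s_jb=b,\qquad\gamma:=\norm{b\xi_c}>0,\qquad\norm{\Lambda(b)},\norm{\Lambda(c)}\le K\gamma.$$
If $N$ is not finite, take any non-zero contraction $b\in q\Np$ and any contraction $c\in\Np$ with $b\xi_c\ne0$. These do not depend on $m$.

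If $N$ is finite, write $\psi=\mathrm{tr}(\varrho\,\cdot)$ for a normal semifinite faithful trace and a non-singular positive density $\varrho$. Choose a non-zero projection $e_0$ with $m$ orthogonal equivalent copies. By comparison theory, there is $t>0$ such that $1_{[t,2t)}(\varrho)$ majorizes a non-zero projection $e\precsim e_0$ of finite trace. Take $b=c=e$. Then $\norm{\Lambda(e)}^2\le2t\,\mathrm{tr}(e)$ and $\gamma^2=\mathrm{tr}((e\varrho^{1/2}e)^2)\ge t\,\mathrm{tr}(e)$. So the claim holds with $K=\sqrt2$.

Put $x_j=m^{-1/2}s_jb$. Then (3) holds, because $\sum x_j^*x_j=b^*b$ and the $s_j$ have orthogonal ranges. Let $u$ be the direct sum of $m$ copies of $V$, and set
$$\zeta=\gamma^{-1}(\Lambda(x_j))_j,\qquad\eta=\gamma^{-1}(c'^*c'\Lambda(x_j))_j,\qquad v=(u\zeta)^*,\qquad\tilde v=(u\eta)^*.$$
We have $\norm\zeta,\norm\eta\le K$, and $\la\zeta,\eta\ra=\gamma^{-2}\sum\norm{x_j\xi_c}^2=1$ by (F4). Since $u$ has self-adjoint entries, $v=u\bar\zeta$ and $\tilde v=u\bar\eta$. So (1) holds, and (2) holds with $v'=(1)$. By Lemma \ref{l:symbol}, \eqref{e:inner} and (F4), the sum in (4) is the scalar
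$$\gamma^{-2}\sum_j\la c'\Lambda(T(x_j)),c'\Lambda(x_j)\ra=\gamma^{-2}\sum_j\la T(x_j)\xi_c,x_j\xi_c\ra.$$
Its modulus is at most $\gamma^{-1}\norm{\xi_c}\norm{T(x)}_c\le K\norm{T(x)}_c$.

\emph{Case} (C). Here $N$ is not finite, by Lemma \ref{l:correct}. Kaplansky's density theorem, applied to the row $(s_1,\dots,s_m)$, gives $a_1,\dots,a_m\in\Pol$ with $\sum a_la_l^*\le1$ and $\psi(a_l^*a_l)\ge\psi(q)/2$. Decompose each $m^{-1/2}a_l$ into eigenvectors of the modular group with distinct eigenvalues, and let $x=(x_j)$ list all the non-zero components. Then $\sum x_j^*x_j$ and $\sum x_jx_j^*$ are the means, over the modular group, of $\frac1m\sum a_l^*a_l$ and $\frac1m\sum a_la_l^*$. So (3) holds, and
$$\gamma^2:=\sum_j\psi(x_j^*x_j)\ge\psi(q)/2.$$
By the KMS condition there are $t_j>0$ with $\psi(zx_j^*)=t_j\psi(x_j^*z)$ for all $z\in N$. Put $b_j=\gamma^{-1}t_j^{-1/2}x_j^*$, so that $\sum\psi(b_j^*b_j)=1$. Let $v=\tilde v$ be the direct sum of the columns $V\Lambda(b_j)$, each restricted to the finitely many blocks on which it is supported. Then (1) holds, and Lemma \ref{l:correct} gives (2).

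Write the basis of $L^2(\G)$ as $(\Lambda(e_i))$ with $e_i\in\Pol$. For $b\in\Pol$ and $y=V\Lambda(b)$ we have the finite sums
$$\Gamma(b)=\sum_ie_i\ten y_i,\qquad\Gamma(T(b^*))=\sum_ie_i^*\ten T(y_i^*).$$
Applying $\psi\ten\id$ to $\Gamma(T(b^*)b)$ gives $\psi(T(b^*)b)1=\sum_iT(y_i^*)y_i$. Hence the sum in (4) is the scalar
$$\sum_j\psi(T(b_j^*)b_j)=\gamma^{-2}\sum_j\psi(x_j^*T(x_j)).$$
Its modulus is at most $\gamma^{-1}\norm{T(x)}_c$, so $K=(2/\psi(q))^{1/2}$ works.\end{proof}

\begin{prop}\label{p:average} Assume {\rm(T)} or {\rm(C)}, and that $N$ is not subhomogeneous. Suppose that there is a module projection $E$. Then there is a constant $C$ such that, for each $m\ge1$, some module projection $F$ satisfies
$$\max\big(\norm{F(Z)}_c,\norm{F^\dagger(Z)}_c\big)\le C\big(\norm Z_c+m^{-1/2}\norm Z_r\big)$$
for all covariant columns $Z$ of finite row norm.\end{prop}

\begin{proof} Let $a,\tilde a$ be columns in $N$ for one corepresentation, with $\norm a_r<\infty$ and $\sum\tilde a_i^*a_i=1$. For a module projection $\Phi$, define
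$$\mathsf L_{a,\tilde a}\Phi(X)=\sum_i\tilde a_i^*\Phi(a_iX),\qquad\mathsf R_{a,\tilde a}\Phi(X)=\sum_i\Phi(Xa_i^*)\tilde a_i.$$
Then $\mathsf R_{a,\tilde a}\Phi=(\mathsf L_{a,\tilde a}\Phi^\dagger)^\dagger$. By Lemma \ref{l:columns}(2), both maps are module projections, of norm at most $\norm\Phi\norm{\tilde a}_c(\norm a_c+\norm a_r)$. By Lemma \ref{l:fubini}, the operations $\mathsf L_{a,\tilde a}$ and $\mathsf R_{a,\tilde a}$ commute.

Take $v,\tilde v,v',x$ from Lemma \ref{l:test}. Put $a=v'v$, $\tilde a=v'\tilde v$ and
$$F=\mathsf L_{a,\tilde a}\mathsf R_{a,\tilde a}E.$$
Then $F^\dagger=\mathsf L_{a,\tilde a}\mathsf R_{a,\tilde a}E^\dagger$, so it is enough to estimate $F$. Let $E_1=\mathsf R_{v',v'}E$ and $E_2=\mathsf R_{v,\tilde v}E_1$. Then $\norm{E_1}\le2\norm E$ and $E_2=\mathsf R_{a,\tilde a}E$.

Let $Y$ be a $u$-column of finite row norm. By \eqref{e:GT} and Lemma \ref{l:columns}(1), $E_2(Y)=u\zeta$ for some $\zeta$. If $\zeta\ne0$, put $y=u\zeta/\norm\zeta$. By Lemma \ref{l:columns}(2),
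$$T(z)=\sum_ky_k^*E_1(Y_kz),\qquad z\in N,$$
is a module map. Lemma \ref{l:fubini} gives
$$\norm\zeta1=\sum_ky_k^*E_2(Y_k)=\sum_iT(v_i^*)\tilde v_i.$$
Using parts (4) and (3) of Lemma \ref{l:test}, together with \eqref{e:GT}, we obtain
$$\norm{E_2(Y)}_c\le K\norm{T(x)}_c\le K\norm{E_1(Yx)}_c\le2K\norm E\big(\norm Y_c+m^{-1/2}\norm Y_r\big).$$

Finally, apply this to $Y=aZ$, for which $\norm Y_c\le K\norm Z_c$ and $\norm Y_r\le2K\norm Z_r$. Since $F(Z_k)=\sum_i\tilde a_i^*E_2(a_iZ_k)$, we have $\norm{F(Z)}_c\le K\norm{E_2(Y)}_c$. The result follows with $C=4K^3\norm E$.\end{proof}

\section{Main Result \& Applications}

We can now prove the main theorem. No bound on the norms of extensions or projections is assumed in any of its conditions.

\begin{thrm}\label{t:main} For a locally compact quantum group $\G$, the following are equivalent:
\begin{enumerate}
\item $\Gh$ is amenable;
\item $\B(L^2(\G))$ is injective in $\mathbf{mod}-(\T(L^2(\G)),\rhd)$;
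\item $(\T(L^2(\G)),\rhd)$ is flat as a left Banach module over itself;
\item $L^\infty(\G)$ is injective in $\mathbf{mod}-L^1(\G)$;
\item there is a column and row bounded $L^1(\G)$-module projection of $\B(L^2(\G))$ onto $L^\infty(\G)$;
\item $\G$ is co-amenable.
\end{enumerate}
If $\G$ is compact or has trivial scaling group, they are also equivalent to:
\begin{enumerate}\setcounter{enumi}{6}
\item there is a bounded $L^1(\G)$-module projection of $\B(L^2(\G))$ onto $L^\infty(\G)$.
\end{enumerate}\end{thrm}

\begin{proof} $(1)\Rightarrow(2),(4)$: Both modules are $1$-injective by \cite[Theorem 5.1]{C}.

$(4)\Rightarrow(5)$: Extend $\id_N$ to a morphism on $(\B,\lhd)$.

$(2)\text{ or }(3)\Rightarrow(5)$: We adapt the argument of \cite[Corollary 4.3 and Theorem 5.1]{C}. Give $\B\oten\B$ the action
$$Y\rhd\nu=(\nu\ten\id\ten\id)(\Gamma^r\ten\id)(Y),\qquad\nu\in\T.$$
Then $\Gamma^r:\B\to\B\oten\B$ is a completely isometric morphism. Under (2) it has a bounded module left inverse $\Phi$. The same is true under (3), because $Y\mapsto(\nu\mapsto(\nu\ten\id)(Y))$ is a bounded module homomorphism into $\B(\T,\B)$ which carries $\Gamma^r(X)$ to $\Delta(X)$.

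For $a,b\in L^\infty(\Gh)$ and $\nu\in\T$, let $\nu'=\nu(a\,\cdot\,b)$. Since $V$ commutes with $a\ten1$ and $b\ten1$,
$$\Phi((a\ten1)Y(b\ten1))\rhd\nu=\Phi(Y\rhd\nu')=\Phi(Y)\rhd\nu'=(a\Phi(Y)b)\rhd\nu.$$
As $\Gamma^r$ is injective, $\Phi$ is an $L^\infty(\Gh)$-bimodule map. It is therefore completely bounded, by Lemma \ref{l:smith}.

If $Y\in N\oten\B$ and $\nu$ vanishes on $N$, then $\Phi(Y)\rhd\nu=\Phi(Y\rhd\nu)=0$. Hence $\Gamma^r(\Phi(Y))\in N\oten N$, and (F5) gives $\Phi(Y)\in N$. So $E=\Phi\circ\Gamma^l$ is a completely bounded projection onto $N$. It is a module map because $\Gamma^l(X\lhd f)=\Gamma^l(X)\rhd\nu$ whenever $\nu$ extends $f$.

$(5)\Rightarrow(6)$: Let $C$ be a column bound for both $E$ and $E^\dagger$. If $\G$ were not co-amenable, Proposition \ref{p:split} would give $3C\varepsilon\ge1$ for every $\varepsilon>0$.

$(6)\Rightarrow(1),(3)$: Condition (1) is part of (F6). For (3), take a net $(\xi_\alpha)$ as in (F6) and an ultrafilter $\mathcal U$ refining its order filter. Define $\Phi:\B(\T,\B)\to\B$ by
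$$\la\Phi(\Psi),\nu\ra=\lim_{\mathcal U}\la\Psi(\nu),\om_{\xi_\alpha}\ra.$$
This is a contractive module homomorphism. It is a left inverse of $\Delta$, since $(\id\ten\om_{\xi_\alpha})\Gamma^r(X)\to X$ weak* for all $X\in\B$.

Clearly $(5)\Rightarrow(7)$. It remains to prove $(7)\Rightarrow(6)$ in cases (T) and (C). If $N$ is subhomogeneous, every bounded map into $N$ is completely bounded \cite[Chapter 8]{Pa}, so (5) holds. Otherwise, let $C$ be the constant of Proposition \ref{p:average}, and suppose that $\G$ is not co-amenable. Take $Z,Z'$ of finite row norm from Proposition \ref{p:split}, with $\varepsilon=1/(6C)$. Applying \eqref{e:key} to the projections $F$ of Proposition \ref{p:average}, we find that for every $m$
$$1\le\norm{F(Z)}_c+2\norm{F^\dagger(Z')}_c\le\tfrac12+Cm^{-1/2}\big(\norm Z_r+2\norm{Z'}_r\big).$$
This is false for large $m$.\end{proof}

The co-commutative quantum group associated with a locally compact group has trivial scaling group. We therefore obtain a characterization of amenable groups in which operator spaces do not appear.

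\begin{cor}\label{c:groups} A locally compact group $G$ is amenable if and only if there is a bounded $A(G)$-module projection of $\B(L^2(G))$ onto $VN(G)$.\end{cor}

The module condition cannot be omitted. For example, $VN(SL(2,\mathbb R))$ is the range of a conditional expectation, although by Corollary \ref{c:groups} it is not the range of any bounded module projection.

Theorem \ref{t:main} also shows that the injectivity constant of $L^\infty(\G)$ is either $1$ or infinite. This has a consequence for relative injectivity in the sense of \cite[\S2]{C}, which was obtained in \cite[\S3]{CT} for duals of groups containing a closed copy of $\mathbb F_2$.

\begin{cor} Let $\G$ be a locally compact quantum group.
\begin{enumerate}
\item If $L^\infty(\G)$ is $C$-injective in $\mathbf{mod}-L^1(\G)$ for some $C$, then it is $1$-injective.
\item If $L^\infty(\G)$ is an injective von Neumann algebra and $\Gh$ is not amenable, then $L^\infty(\G)$ is not relatively $C$-injective in $\mathbf{mod}-L^1(\G)$ for any $C$.
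\end{enumerate}\end{cor}

\begin{proof} For (1), combine Theorem \ref{t:main} with \cite[Theorem 5.1]{C}. For (2), a relatively $C$-injective module which is a $1$-injective operator space is $C$-injective by \cite[Proposition 2.3]{C}, and Theorem \ref{t:main} applies.\end{proof}

\begin{remark} We do not know whether condition (7) of Theorem \ref{t:main} implies the others for every $\G$. The inequality \eqref{e:key} holds in full generality. What is missing for non-compact $\G$ with non-trivial scaling group is control of the row norms of covariant columns, which came from the boundedness of the antipode in case (T) and from Lemma \ref{l:correct} in case (C).\end{remark}

\end{document}
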